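\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\LIS}{\operatorname{LIS}}
\newcommand{\LDS}{\operatorname{LDS}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\inv}{\operatorname{Inv}}
\newcommand{\bin}{\operatorname{Bin}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}

\begin{document}
\title{Fluctuations of the Longest Increasing Subsequence\\ in a Mallows Permutation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the fluctuations of the length of the longest increasing subsequence of a Mallows permutation of size $n$ with parameter $q<1$. When $q\to1$ and $n(1-q)\to\infty$, Bhatnagar and Peled showed that this length is asymptotic to $n\sqrt{1-q}$, and asked for its variance and limit law. Throughout this range we prove that the variance is asymptotic to a constant times $n(1-q)^{2/3}$ and that the limit is Gaussian. We also find a correction of order $n(1-q)^{5/6}$ to the mean.

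The limit is Tracy--Widom when $n(1-q)\to0$. When $n(1-q)$ has a finite positive limit a third law appears, that of a passage time in the directed landscape with a quadratic potential. Over the whole range $0<q<1$, the central limit theorem holds if and only if $nq(1-q)\to\infty$. We also prove the law of large numbers conjectured by Bhatnagar and Peled for the longest decreasing subsequence.
\end{abstract}

\section{Introduction}

In a uniform permutation of $n$ elements, the longest increasing subsequence has length close to $2\sqrt n$, by the work of Logan and Shepp \cite{LS} and Vershik and Kerov \cite{VK}. Baik, Deift and Johansson \cite{BDJ} showed that its fluctuations have order $n^{1/6}$ and follow the GUE Tracy--Widom law. This paper describes what happens to these fluctuations when the permutation is biased towards the identity.

For $0<q<1$ the Mallows measure on $S_n$ is
\[
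\mu_{n,q}(\pi):=\frac{(1-q)^n}{(q)_n}\,q^{\inv(\pi)},\qquad (q)_n:=\prod_{i=1}^n(1-q^i),
\]
where $\inv(\pi)$ counts the pairs $i<j$ with $\pi(i)>\pi(j)$. We write $\LIS(\pi)$ and $\LDS(\pi)$ for the lengths of the longest increasing and decreasing subsequences, and $L_n:=\LIS(\pi)$ when $\pi\sim\mu_{n,q}$. The parameter $q$ may depend on $n$. Throughout,
\[
N:=\frac1{1-q},\qquad \beta:=n(1-q),\qquad \lambda:=(N/4)^{1/6},\qquad \tau(\beta):=2\cosh^{-1}(e^{\beta/2}).
\]
Note that $\tau(\beta)\sim2\sqrt\beta$ as $\beta\to0$, and that
\begin{equation}\label{eq:tau}
\tau(\beta)=\beta+2\log2+O(e^{-\beta}).
\end{equation}

Mueller and Starr \cite{MS} proved that $L_n\sim\sqrt N\,\tau(\beta)$ in probability when $\beta$ converges. Bhatnagar and Peled \cite[Theorem 1.2]{BP} proved that $L_n\sim n\sqrt{1-q}$ when
\begin{equation}\label{eq:regime}
q\to1\quad\text{and}\quad n(1-q)\to\infty.
\end{equation}
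They also showed that $\var(L_n)\le n-1$. They asked whether the variance in the range \eqref{eq:regime} has the form $n^a(1-q)^b$, and whether the limit law is Gaussian, Tracy--Widom or something else \cite[Section 8, Question 1]{BP}. Basu and Bhatnagar \cite{BB} then proved a central limit theorem for fixed $q$, using a regenerative structure. Dey, Joseph and Peled \cite{DJP} studied the related model of Poisson last passage percolation in a thin diagonal strip, obtaining a Gaussian limit and the variance exponent. We know of no earlier determination of the order of the variance, or of the limit law, in the range \eqref{eq:regime} or for $\beta$ of order one.

An informal calculation suggests the answer. Shrink the plot of $\pi$ by a factor $N$. The density of points at distance $u$ from the diagonal is then about proportional to $\sech^2u$, so a path at small distance $u$ loses order $\sqrt Nu^2$ points per unit length. In a homogeneous environment, an optimal path of unit length would wander by $N^{-1/6}$ and its number of points would fluctuate by $N^{1/6}$. At $u=N^{-1/6}$ the loss is also of order $N^{1/6}$. One thus expects the path to be confined on this scale, and to consist of about $\beta$ nearly independent stretches, each with variance of order $N^{1/3}$. Our main result confirms this.

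\begin{theorem}\label{thm:gauss}
There are absolute constants $\kappa,\sigma>0$ such that, whenever \eqref{eq:regime} holds,
\begin{align*}
\E L_n&=\frac{\tau(n(1-q))}{\sqrt{1-q}}-(\kappa+o(1))\,n(1-q)^{5/6},\\
\var(L_n)&=(\sigma^2+o(1))\,n(1-q)^{2/3},
\end{align*}
and
\[
\frac{L_n-\E L_n}{\sigma\sqrt n\,(1-q)^{1/3}}\to\mathcal N(0,1)\quad\text{in distribution}.
\]
\end{theorem}

No relation between the two rates in \eqref{eq:regime} is required. In particular, by letting $n$ grow very fast, the constant $c(q):=\lim_n\E L_n/n$ of \cite[Section 8, Question 5]{BP} satisfies
\[
c(q)=\sqrt{1-q}-(\kappa+o(1))(1-q)^{5/6}\qquad(q\uparrow1).
\]

To describe the constants, and the case of bounded $\beta$, let $\cL(\xi,s;\zeta,t)$ be the directed landscape of Dauvergne, Ortmann and Vir\'ag \cite{DOV}. The length of a continuous path $\gamma:[0,T]\to\mathbb R$ is
\[
\|\gamma\|_\cL:=\inf_{0=t_0<\dots<t_k=T}\ \sum_{i=1}^k\cL(\gamma(t_{i-1}),t_{i-1};\gamma(t_i),t_i).
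\]
Define
\begin{equation}\label{eq:Z}
\cZ_T:=\sup_{\gamma(0)=\gamma(T)=0}\Big(\|\gamma\|_\cL-\int_0^T\gamma(t)^2\,dt\Big).
\end{equation}
We show that $\kappa=2^{-1/3}\kappa_0$ and $\sigma=2^{-1/3}\sigma_0$, where
\begin{equation}\label{eq:constants}
\kappa_0:=-\lim_{T\to\infty}\frac{\E\cZ_T}{T},\qquad \sigma_0^2:=\lim_{T\to\infty}\frac{\var(\cZ_T)}{T}.
\end{equation}
Let $\chi$ denote a GUE Tracy--Widom random variable.

\begin{theorem}\label{thm:cross}
Let $n\to\infty$ with $q<1$ and $n(1-q)\to\beta_*\in[0,\infty)$. The following limits hold in distribution, with convergence of all moments.
\begin{enumerate}
\item[(i)] If $\beta_*=0$ then $\big(L_n-\sqrt N\,\tau(\beta)\big)/n^{1/6}\to\chi$.
\item[(ii)] If $\beta_*>0$ then $\big(L_n-\sqrt N\,\tau(\beta)\big)/\lambda\to\cZ_{\tau(\beta_*)}$.
\end{enumerate}
The limit in (ii) is not Gaussian, and is not distributed as $a\chi+b$ for any $a>0$ and $b\in\mathbb R$.
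\end{theorem}

Together with a simpler argument for $q$ away from $1$, these results give a statement covering all values of the parameters.

\begin{theorem}\label{thm:all}
There are absolute constants $c,C>0$ such that for all $n\ge2$ and $0<q<1$,
\[
c\le\frac{\var(L_n)}{nq(1-q)^{2/3}+qn^{1/3}}\le C.
\]
For any sequence $(q_n)$ in $(0,1)$, the variable $(L_n-\E L_n)/\sqrt{\var(L_n)}$ converges in distribution to $\mathcal N(0,1)$ if and only if $nq_n(1-q_n)\to\infty$.
\end{theorem}

The same tools prove the conjecture of \cite[Remark 1.6]{BP} on decreasing subsequences.

\begin{theorem}\label{thm:lds}
Let $\pi_n\sim\mu_{n,q}$, where $n(1-q)\to\infty$ and $(1-q)\log^2n\to0$. Then $\sqrt{1-q}\,\LDS(\pi_n)$ converges in probability to the number $\pi=3.14\ldots$
\end{theorem}

\noindent{\bf Notation and policy on constants:} We write $\sd(X)$ for the standard deviation and $\|X\|_k$ for the $L^k$ norm. The letters $C,c$ stand for positive constants which may change from line to line. They are absolute unless a dependence is indicated, as in $C_k$.

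\subsection{Techniques}

The regenerations used in \cite{BB} become exponentially rare in $N$ as $q\to1$, and we do not use them. For $\beta$ up to a power of $\log n$ we instead couple $\pi$ with independent points, accurately enough to preserve the fluctuations of $\LIS$. Up to a change of coordinates their density is the one found by Starr \cite{S}, who observed that it solves Liouville's equation. The resulting symmetry makes the law of a passage time across a rectangle depend only on the mass of the rectangle.

The corresponding Poisson process is a thinning of a homogeneous one, for which convergence to $\cL$ is a theorem of Dauvergne and Vir\'ag \cite{DV}. Counting the points deleted from a fixed geodesic overestimates the effect of thinning by a factor of two, since the path can be rerouted. We find the true effect from a rigidity property of the directed landscape, Lemma~\ref{lem:rigid}.

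The Gaussian limit comes from a decomposition into independent blocks, as in Chatterjee and Dey \cite{CD} and in \cite{DJP}. We use it twice. In the Poisson model, a contraction argument bounds the cost of a cut with no logarithmic loss. In the permutation itself, a path-crossing inequality bounds this cost uniformly in $n$, which allows $\beta$ to grow arbitrarily fast.

\subsection{Reader's guide}

Section~\ref{sec:blocks} treats cuts of the permutation and Section~\ref{sec:couple} constructs the coupling. Section~\ref{sec:poisson} contains the estimates for the Poisson model, whose scaling limit is found in Section~\ref{sec:limit}. Theorems~\ref{thm:gauss}--\ref{thm:all} are proved in Section~\ref{sec:inc} and Theorem~\ref{thm:lds} in Section~\ref{sec:dec}. Section~\ref{sec:open} lists some remaining problems.

\section{Cutting a Mallows permutation into blocks}\label{sec:blocks}

In this section we compare $L_n$ with a sum of independent variables. Let $\pi\sim\mu_{n,q}$, drawn as the set of points $(i-\frac12,\pi(i)-\frac12)$. We use the displacement bound of \cite[Theorem 1.1]{BP},
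\begin{equation}\label{eq:disp}
\P(|\pi(i)-i|\ge j)\le2q^j\qquad(j=1,2,\dots).
\end{equation}

\subsection{Basic properties}

The \emph{pattern} of a finite planar set is the permutation recording the order of its heights, read from left to right. The following property is standard.

\begin{lemma}\label{lem:rect}
Let $Q\subseteq[0,n]^2$ be an axis-parallel rectangle with integer corners. Given the points of $\pi$ outside $Q$, the pattern of the points in $Q$ has law $\mu_{k,q}$, where $k$ is their number.
\end{lemma}

\begin{proof}
The conditioning determines the rows and columns used in $Q$, and every matching between them is possible. An outside point lies to the left of, to the right of, above or below all of $Q$. Hence the number of inversions it forms with inside points does not depend on the matching.
\end{proof}

In particular, the patterns on disjoint intervals of positions are independent Mallows permutations, as shown in \cite[Section 2.1]{BP}.

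\subsection{The cost of a cut}

Let $L_{a,b}$ be the $\LIS$ of $\pi(a+1),\dots,\pi(b)$, and put
\[
\Gamma_b:=L_{0,b}+L_{b,n}-L_{0,n},\qquad J_b:=|\{i\le b:\pi(i)>b\}|=|\{i>b:\pi(i)\le b\}|.
\]

\begin{proposition}\label{prop:cut}
For every $b$ we have $\|\Gamma_b\|_2\le CN\sqrt q$. If $1\le m\le b\le n-m$ then
\begin{equation}\label{eq:cut}
\|\Gamma_b-(2\E L_m-\E L_{2m})\|_2\le4\sd(L_m)+2\sd(L_{2m})+CNq^{m/2}.
\end{equation}
\end{proposition}

\begin{proof}
Optimal subsequences of the two blocks can be concatenated after deleting the points counted in the two expressions for $J_b$. Thus $0\le\Gamma_b\le2J_b$, and \eqref{eq:disp} gives $\|J_b\|_2\le\sum_{j\ge1}\sqrt{2q^j}\le CN\sqrt q$.

For integer points $v\le w$ of $[0,n]^2$, let $\Lambda(v,w)$ be the largest number of points of $\pi$ on an up-right path from $v$ to $w$. Suppose that $v,v'\le w,w'$, that $v$ is weakly northwest of $v'$, and that $w$ is weakly northwest of $w'$. A path from $v$ to $w'$ must meet a path from $v'$ to $w$. Exchanging their tails gives the familiar inequality
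\[
\Lambda(v,w')+\Lambda(v',w)\le\Lambda(v,w)+\Lambda(v',w').
\]
It follows that, for $v\in[0,b]^2$ and $w\in[b,n]^2$, the quantity
\[
F(v,w):=\Lambda(v,(b,n))+\Lambda((b,0),w)-\Lambda(v,w)
\]
is non-decreasing as $v$ moves northwest and as $w$ moves southeast. Since $\Gamma_b=F((0,0),(n,n))$,
\begin{equation}\label{eq:sandwich}
F((b-m,0),(b+m,n))\le\Gamma_b\le F((0,b-m),(n,b+m)).
\end{equation}
The three terms in the lower bound are distributed as $L_m$, $L_m$ and $L_{2m}$. The three rectangles in the upper bound contain $m+A$, $m+A'$ and $2m$ points, where
\[
A:=|\{i>b:\pi(i)\le b-m\}|,\qquad A':=|\{i\le b:\pi(i)>b+m\}|.
\]
Keep only the leftmost $m$ points in each of the first two rectangles. This changes the upper bound by at most $A+A'$, and by Lemma~\ref{lem:rect} its three terms are then also distributed as $L_m$, $L_m$ and $L_{2m}$. Finally, $\|A+A'\|_2\le CNq^{m/2}$ by \eqref{eq:disp}. Subtracting $2\E L_m-\E L_{2m}$ in \eqref{eq:sandwich} and adding the $L^2$ norms of the two bounds proves \eqref{eq:cut}.
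\end{proof}

\subsection{Almost additive families}

\begin{lemma}\label{lem:add}
Let $X_{i,j}$, $0\le i<j\le k$, be square integrable. Assume that the families $(X_{i,j})_{[i,j]\subseteq I}$ are mutually independent whenever $I$ ranges over intervals with disjoint interiors, and that
\[
\|X_{h,j}-X_{h,i}-X_{i,j}\|_2\le K\qquad(h<i<j).
\]
Then $D:=X_{0,k}-\sum_{i=1}^kX_{i-1,i}$ satisfies $|\E D|\le Kk$ and $\sd(D)\le4K\sqrt k$.
\end{lemma}

\begin{proof}
Bisect $[0,k]$ repeatedly, as evenly as possible. This expresses $D$ as a sum of $k-1$ errors, each of $L^2$ norm at most $K$. The errors in generation $g$ are independent and there are at most $2^g$ of them. Hence $\sd(D)\le K\sum_{0\le g<\lceil\log_2k\rceil}2^{g/2}\le4K\sqrt k$.
\end{proof}

\section{Comparison with independent points}\label{sec:couple}

In this section we couple $\pi$ with a sample of $n$ independent points of density $f/\beta$ on $[0,\beta]\times[0,\infty)$, where
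\[
f(x,y):=\frac{e^{x+y}}{(e^x+e^y-1)^2}.
\]
Note that $\int_0^\infty f(x,y)\,dy=1$ for each $x\ge0$.

\begin{proposition}\label{prop:couple}
Fix $0<\alpha<\frac12$ and put $\eta:=n^{-\alpha}$. For $\beta\le\log^4n$, the permutation $\pi\sim\mu_{n,q}$ can be coupled with the pattern $\pi'$ of this sample so that, for all $r>0$,
\[
\P\big(|M-M'|>2\eta\max(M,M')+r\big)\le2e^{-r}+\exp(-n^{1-2\alpha+o(1)}).
\]
Here $(M,M')$ is either $(\LIS(\pi),\LIS(\pi'))$ or $(\LDS(\pi),\LDS(\pi'))$, and the $o(1)$ is uniform as $n\to\infty$.
\end{proposition}

\subsection{A continuous Mallows process}

Let $\varepsilon:=1-q$. We generate positive numbers $y_1,y_2,\dots$ successively. Given $y_1,\dots,y_i$, set
\[
\rho_i(y):=q^{|\{j\le i\,:\,y_j>y\}|},\qquad H_i(y):=\int_0^y\rho_i,\qquad f_i:=\rho_ie^{-H_i},
\]
and draw $y_{i+1}$ from the probability density $f_i$. This is the geometric sampling procedure of Gnedin and Olshanski \cite{GO} applied to the points of a Poisson process, but we verify what we need directly. The variables $E_i:=H_{i-1}(y_i)$ are independent standard exponentials, and
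\begin{equation}\label{eq:rec}
\begin{aligned}
H_i(y)&=H_{i-1}(y)-\varepsilon\min(H_{i-1}(y),E_i),\\
\log\rho_i(y)&=\log\rho_{i-1}(y)+(\log q)\,\mathbf 1_{\{E_i>H_{i-1}(y)\}}.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:process}
The relative order of $y_1,\dots,y_n$ has law $\mu_{n,q}$.
\end{lemma}

\begin{proof}
The joint density is $\prod_if_{i-1}(y_i)=q^{\inv(y)}\exp(-\sum_iE_i)$. Since $\varepsilon E_i=\int_0^\infty(\rho_{i-1}-\rho_i)$, we have $\varepsilon\sum_iE_i=\int_0^\infty(1-\rho_n)$. This is a symmetric function of $y_1,\dots,y_n$.
\end{proof}

Independently of $(y_i)$, let $x_1<\dots<x_n$ be the order statistics of $n$ uniform points of $[0,\beta]$. Call $i$ \emph{good} if
\[
|\log f_{i-1}(y)-\log f(x_i,y)|\le\eta\quad\text{for all }y\ge0.
\]
The next proof compares a Markov chain with a differential equation; see Jasi\'nska and R\'ath \cite{JR} for a related approach to the permuton limit.

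\begin{lemma}\label{lem:good}
Under the assumptions of Proposition~\ref{prop:couple}, all $i\le n$ are good with probability at least $1-\exp(-n^{1-2\alpha+o(1)})$.
\end{lemma}

\begin{proof}
Let $H(x,y):=\log(1+(e^y-1)e^{-x})$ and $\rho:=\partial_yH$. Then
\[
f=\rho e^{-H},\qquad\partial_xH=e^{-H}-1,\qquad\partial_x\log\rho=-e^{-H},\qquad H(0,y)=y.
\]
Put $\theta:=\eta/\log^9n$. For fixed $y$, suppressed in the notation, consider the martingales
\[
A_i:=\varepsilon\sum_{j\le i}\big(1-e^{-H_{j-1}}-\min(H_{j-1},E_j)\big),\qquad A_i':=\varepsilon\sum_{j\le i}\big(\mathbf 1_{\{E_j>H_{j-1}\}}-e^{-H_{j-1}}\big).
\]
The summands have uniformly exponential conditional tails, and $\varepsilon\le n^{-1}\log^4n$. By Bernstein's inequality and a union bound, outside an event of the stated probability we have $|A_i|,|A_i'|\le\theta$ for all $i\le n$ and all $y\in n^{-1}\mathbb Z\cap[0,n]$. At the same cost we may assume that $|x_i-(i-1)\varepsilon|\le\theta$ and $(1+\beta)E_i<n$ for all $i\le n$.

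Fix $y$ in this grid and let $e_i:=H_i-H(i\varepsilon,y)$. By \eqref{eq:rec} and the mean value theorem there are $a_i\in[0,\varepsilon]$ such that
\[
e_i-A_i=(1-a_i)(e_{i-1}-A_{i-1})-a_iA_{i-1}+O(\varepsilon^2).
\]
As $n\varepsilon^2\le\theta$ for large $n$, this gives $|e_i|\le C(1+\beta)\theta$. The second line of \eqref{eq:rec} now yields
\[
\log\rho_i=-\varepsilon\sum_{j\le i}e^{-H_{j-1}}+O(\theta)=\log\rho(i\varepsilon,y)+O((1+\beta)^2\theta).
\]
Both estimates extend to all $y\in[0,n]$, because $H_i$ and $\rho_i$ are monotone while $H$ and $\log\rho$ are $1$-Lipschitz in $y$. Since $\log f$ is $1$-Lipschitz in $x$, we obtain
\[
|\log f_{i-1}(y)-\log f(x_i,y)|\le C(1+\beta)^2\theta=o(\eta)\qquad(0\le y\le n).
\]
Lastly, \eqref{eq:rec} implies $y_i\le E_i+\varepsilon\sum_{j<i}E_j<n$. So for $y\ge n$ we have $f_{i-1}(y)=f_{i-1}(n)e^{n-y}$, while $f(x_i,y)=f(x_i,n)e^{n-y}(1+O(e^{\beta-n}))$. The estimate thus holds for these $y$ too.
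\end{proof}

\subsection{Proof of the comparison}

\begin{proof}[Proof of Proposition~\ref{prop:couple}]
Given $x=(x_i)$ and the earlier pairs, draw $(y_i,y_i')$ from the maximal coupling of $f_{i-1}$ and $f(x_i,\cdot)$. The points $(x_i,y_i)$ have a Mallows pattern by Lemma~\ref{lem:process}, and the points $(x_i,y_i')$ form the required sample. If $i$ is good then, whichever of $y_i,y_i'$ is revealed first and whatever its value, the other differs from it with conditional probability at most $1-e^{-\eta}\le\eta$.

Given $x$ and the earlier pairs, the law of $y_i$ depends only on $y_1,\dots,y_{i-1}$, and that of $y_i'$ only on $x_i$. We may therefore generate either sequence in full, and then generate the other one term by term from the conditional laws of the maximal coupling. Choose an optimal subsequence of the sequence generated first, say of length $m$. The number of its good indices at which the sequences disagree is stochastically dominated by $\bin(m,\eta)$, and
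\begin{equation}\label{eq:chernoff}
\P(\bin(m,\eta)>2\eta m+r)\le e^{-2\eta m-r+(e-1)\eta m}\le e^{-r}.
\end{equation}
Applying this in both directions, together with Lemma~\ref{lem:good}, finishes the proof.
\end{proof}

\section{The Poisson model}\label{sec:poisson}

In this section we replace the sample by a Poisson process and show that its passage times are almost additive. We assume that $\lambda\ge1$, and recall that $\sqrt N=2\lambda^3$.

\subsection{Geometry}

The substitution $X=e^x-\frac12$, $Y=e^y-\frac12$, followed by $X=e^{t-u}$, $Y=e^{t+u}$, turns $f\,dx\,dy$ into
\[
\nu:=\frac{dX\,dY}{(X+Y)^2}=\tfrac12\sech^2u\,dt\,du.
\]
We consider $\nu$ on the whole $(t,u)$-plane, and call $t$ time. The coordinatewise order becomes $(s,u)\preceq(t,v)$ if $|v-u|\le t-s$, and increasing paths become graphs of $1$-Lipschitz functions of time.

Let $\bar\Pi$ be a Poisson process of intensity $2\lambda^6\,dt\,du$ whose points carry independent uniform marks in $[0,1]$. Let $\Pi$ consist of the points with mark at most $\sech^2u$, so that $\Pi$ has intensity $N\nu$. For $p\preceq p'$, let $G(p,p')$ be the largest number of points of $\Pi\setminus\{p\}$ on an increasing path from $p$ to $p'$. Optimal paths are called geodesics. Put $G_t:=G((0,0),(t,0))$, and define $\bar G_t$ in the same way from $\bar\Pi$.

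\begin{lemma}\label{lem:sym}
If a rectangle $[X_1,X_2]\times[Y_1,Y_2]$ has $\nu$-mass $A$, where $Y_2=\infty$ is allowed, then the length of the longest chain of $\Pi$ in it is distributed as $G_{\tau(A)}$. In particular, for $p=(s,u)\preceq p'=(t,v)$, the variable $G(p,p')$ is distributed as $G_{d(p,p')}$, where
\begin{equation}\label{eq:d}
\cosh d(p,p')=\frac{\cosh(t-s)+\sinh u\sinh v}{\cosh u\cosh v}.
\end{equation}
\end{lemma}

\begin{proof}
Integration shows that $F(X,Y):=\nu([X_1,X]\times[Y_1,Y])$ satisfies
\[
1-e^{-F(X,Y)}=\frac{X-X_1}{X+Y_1}\cdot\frac{Y-Y_1}{Y+X_1}.
\]
In the order-preserving coordinates $a=F(X,Y_2)$, $b=F(X_2,Y)$ this reads
\[
1-e^{-F}=\frac{(1-e^{-a})(1-e^{-b})}{1-e^{-A}}\qquad(0\le a,b\le A).
\]
So the law of the longest chain depends only on $A$. For the rectangle with corners $p,p'$, the first formula shows that $\cosh\tau(A)=2e^A-1$ equals the right side of \eqref{eq:d}. In particular $\tau(A)=t$ for the corners $(0,0)$ and $(t,0)$.
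\end{proof}

The right side of \eqref{eq:d} is the inner product, in signature $(-,+,+)$, of the images of $p$ and $p'$ under $(t,u)\mapsto(\sinh t,\cosh t,\sinh u)/\cosh u$. Thus $d$ is proper time in two-dimensional de Sitter space. It satisfies
\begin{equation}\label{eq:triangle}
d(p,p')+d(p',p'')\le d(p,p'')\qquad(p\preceq p'\preceq p''),
\end{equation}
with equality along the timelike central plane sections, that is, along curves $\sinh u=ae^t+be^{-t}$ with $|du/dt|<1$.

\subsection{Moment bounds}

We use the following facts about the homogeneous model. Put $\ell:=\lambda^3t$. By \cite{BDJ},
\begin{equation}\label{eq:BDJ}
(\bar G_t-2\ell)/\ell^{1/3}\to\chi\quad\text{in distribution as }\ell\to\infty.
\end{equation}
Let $U_t$ be the maximum of $|u|$ along a piecewise linear geodesic for $\bar G_t$, chosen without regard to the marks. For every $k\ge1$,
\begin{equation}\label{eq:homog}
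\|\bar G_t-2\ell\|_k\le C_k(1+\ell)^{1/3},\qquad\|U_t\|_k\le C_k\,t\,(1+\ell)^{-1/3}.
\end{equation}
These follow from the moderate deviation bounds of \cite{LM,LMR} and the transversal fluctuation bound of \cite[Theorem 11.1]{BSS}. Both are stated in \cite[Section 2]{HS}, and both estimates are trivial for bounded $\ell$.

\begin{lemma}\label{lem:moments}
For $t>0$, $p\preceq p'$ and $k\ge1$,
\begin{align}
\|\bar G_t-G_t\|_k&\le C_k\big(1+t^2(1+\ell)^{1/3}\big),\label{eq:thin}\\
\|G(p,p')-2\lambda^3d(p,p')\|_k&\le C_k(1+d(p,p'))\lambda.\label{eq:one}
\end{align}
\end{lemma}

\begin{proof}
Since $1-\sech^2u\le u^2$, the number of points of the homogeneous geodesic missing from $\Pi$ is, given the unmarked process, a sum of independent Bernoulli variables with total mean at most $\bar G_tU_t^2$. Its $L^k$ norm is at most $C_k(1+\|\bar G_tU_t^2\|_k)$, so \eqref{eq:homog} gives \eqref{eq:thin}. By Lemma~\ref{lem:sym} it suffices to prove \eqref{eq:one} for $G_t$. For $t\le1$ it follows from \eqref{eq:homog} and \eqref{eq:thin}. For $t>1$, bound $G_t$ above by $\bar G_t$ and below by the sum of the passage times over $\lceil t\rceil$ equal intervals.
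\end{proof}

\begin{corollary}\label{cor:compare}
If $n$ is large and $\beta\le\log^4n$, there is a coupling in which $\|L_n-G_{\tau(\beta)}\|_k\le C_kn^{1/10}$ for all $k$.
\end{corollary}

\begin{proof}
Use Proposition~\ref{prop:couple} with $\alpha=0.45$ and $r=n^{0.05}$. Enlarge or reduce the sample, listed in random order, to an independent Poisson number $n'$ of points with mean $n$. This gives a Poisson process of intensity $N\nu$ on a rectangle of mass $\beta$, whose $\LIS$ we may take to be $G_{\tau(\beta)}$. The smaller sample is a uniformly chosen subset of the larger one. When $|n'-n|\le\eta n$, the number of points lost from an optimal subsequence of length $m$ is hypergeometric with mean at most $\eta m$, and so it too obeys \eqref{eq:chernoff}.

Outside an event whose probability is smaller than every power of $n^{-1}$, we have $|n'-n|\le\eta n$ and, by \eqref{eq:homog}, $G_{\tau(\beta)}\le n^{0.51}$. Hence $|L_n-G_{\tau(\beta)}|\le Cn^{0.06}$ outside such an event. On that event use the bound $n+n'$.
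\end{proof}

\subsection{Almost additivity}

We now use the spatial coordinate $\xi=\lambda u$. The \emph{score} of a path over $[s,t]$ which collects $m$ points is $(m-2\lambda^3(t-s))/\lambda$. Let $\cG(\xi,s;\zeta,t)$ be the maximal score in $\Pi$ from position $\xi$ at time $s$ to position $\zeta$ at time $t$, equal to $-\infty$ if there is no path. Put
\[
Z_{s,t}:=\cG(0,s;0,t).
\]
These variables are superadditive, stationary in time, and independent over intervals with disjoint interiors.

\begin{proposition}\label{prop:near}
There is an absolute constant $K$ such that, if $s-r\ge3$, $t-s\ge3$ and $t-r\le\lambda$, then
\[
\|Z_{r,t}-Z_{r,s}-Z_{s,t}\|_2\le K.
\]
\end{proposition}

We prepare for the proof by studying one step of duration $\Delta\in[3,6]$. For $p=(0,u)$ and $p'=(\Delta,v)$, expanding \eqref{eq:d} gives
\[
2(\Delta-d(p,p'))=\frac{(u^2+v^2)\cosh\Delta-2uv}{\sinh\Delta}+O(u^4+v^4).
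\]
The eigenvalues of the quadratic form are $\tanh(\Delta/2)>0.9$ and $\coth(\Delta/2)<1.11$. Fix a small absolute constant $u_0>0$ and let $I:=[-u_0\lambda,u_0\lambda]$. For $\xi=\lambda u$ and $\zeta=\lambda v$ in $I$ we then have
\begin{equation}\label{eq:quad}
\tfrac45(\xi^2+\zeta^2)\le2\lambda^2(\Delta-d(p,p'))\le\tfrac65(\xi^2+\zeta^2).
\end{equation}

\begin{lemma}\label{lem:sup}
For $\Delta\in[3,6]$, let $W$ be the positive part of
\[
\sup_{\xi,\zeta\in I}\big(\cG(\xi,0;\zeta,\Delta)+\tfrac34(\xi^2+\zeta^2)\big).
\]
Then $\|W\|_2\le C$.
\end{lemma}

\begin{proof}
We extend paths beyond their endpoints, a device used in \cite[Section 10]{BSS}. Divide $I^2$ into cells by the unit grid. For a cell $S$, let $W_S$ be the supremum of $(G(p,p')-2\lambda^3d(p,p'))/\lambda$ over the corresponding pairs $p,p'$. Fix one such pair, draw the curve $\sinh u=ae^t+be^{-t}$ through it, and let $o,o'$ be the points of this curve at times $-1$ and $\Delta+1$. On this time interval the height and slope of the curve are $O(u_0)$. By \eqref{eq:triangle}, the function
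\[
(u,v)\mapsto d(o,o')-d(o,p)-d(p,p')-d(p',o')
\]
is non-negative on $[-2u_0,2u_0]^2$ and vanishes at the fixed pair. For small $u_0$ its second derivatives are uniformly bounded, so it is at most $C\lambda^{-2}$ on the cell.

On the event $W_S>r$, select a witnessing pair $p,p'$ using only the points with times in $(0,\Delta]$. By independence and \eqref{eq:one}, with conditional probability at least $\frac12$,
\[
G(o,p)+G(p',o')\ge2\lambda^3(d(o,p)+d(p',o'))-C\lambda.
\]
Concatenating the three paths gives
\[
\P(W_S>r)\le2\,\P\big(G(o,o')-2\lambda^3d(o,o')>(r-C)\lambda\big).
\]
Hence $\E(W_S)_+^4\le C$ by \eqref{eq:one}. With $c_S:=\frac1{20}\min_S(\xi^2+\zeta^2)$, the lower bound in \eqref{eq:quad} yields
\[
\E W^2\le\sum_S\E(W_S-c_S)_+^2\le C\sum_S(1+c_S)^{-2}\le C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:near}]
The variable $D:=Z_{r,t}-Z_{r,s}-Z_{s,t}$ is non-negative, and $\|D\|_4\le C\lambda$ by \eqref{eq:one}.

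First consider the event that a geodesic from $(r,0)$ to $(t,0)$ reaches $|u|=u_0$, at a point $p$. Let $c_0:=\log\cosh u_0$. Choose $p^-\preceq p\preceq p^+$ with the same $u$-coordinate as $p$ and with times that are consecutive multiples of $c_0$. Then
\[
G((r,0),(t,0))\le G((r,0),p^+)+G(p^-,(t,0)).
\]
By \eqref{eq:d}, and since $\log\cosh$ is $1$-Lipschitz, the value of $d$ for each pair on the right is at most its time difference minus $c_0$. The two values therefore sum to at most $t-r-c_0$. So one of $O(\lambda)$ passage times with deterministic endpoints differs from $2\lambda^3d$ by at least $c\lambda^3$. By \eqref{eq:one} this has probability $O(\lambda^{-4})$, and the event contributes $O(1)$ to $\|D\|_2$.

Next take $r=t_0<\dots<t_k=s$ with all steps in $[3,6]$. For $\xi\in I$, let $h_j(\xi)$ be the best score from position $0$ at time $r$ to position $\xi$ at time $t_j$, among paths lying in $I$ at the times $t_0,\dots,t_j$. This function is upper semicontinuous. Let $m_j$ be the maximum of $h_j(\xi)-\frac34\xi^2$ and let $z_j$ be the least maximizer, so that $m_0=z_0=0$. Lemma~\ref{lem:sup} gives
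\begin{equation}\label{eq:up}
h_{j+1}(\zeta)\le m_j+W_j-\tfrac34\zeta^2\quad(\zeta\in I),\qquad\|W_j\|_2\le C.
\end{equation}
The position $z_j$ is independent of the points after time $t_j$. Going from it to position $0$, and using \eqref{eq:one} and \eqref{eq:quad}, we get
\begin{equation}\label{eq:down}
h_{j+1}(0)\ge m_j+\tfrac34z_j^2-\tfrac65z_j^2-V_j\ge m_j-\tfrac12z_j^2-V_j,\qquad\|V_j\|_2\le C.
\end{equation}
On the other hand, $h_{j+1}(0)\le m_{j+1}\le m_j+W_j-\frac32z_{j+1}^2$ by \eqref{eq:up}. Thus
\[
z_{j+1}^2\le\tfrac13z_j^2+\tfrac23(W_j+V_j),
\]
and so $\|z_j^2\|_2\le C$ for all $j$. Now \eqref{eq:up} and \eqref{eq:down} at $j=k-1$, with $h_k(0)\le Z_{r,s}$, show that
\[
\max_Ih_k\le Z_{r,s}+W_{k-1}+V_{k-1}+\tfrac12z_{k-1}^2.
\]
The error term is bounded in $L^2$. The same argument, run backwards from time $t$, gives a profile $h'$ at time $s$ whose maximum exceeds $Z_{s,t}$ by an amount bounded in $L^2$. Off the event treated first, $Z_{r,t}\le\max_Ih_k+\max_Ih'$. This completes the proof.
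\end{proof}

\section{The scaling limit}\label{sec:limit}

In this section we show that $Z_{0,T}$ converges to $\cZ_T$. We first recall the properties of $\cL$ that we need from \cite{DOV}. It is a random continuous function on $\{(\xi,s;\zeta,t):s<t\}$, stationary in time and independent over time intervals with disjoint interiors. It satisfies the composition law
\[
\cL(\xi,r;\zeta,t)=\max_z\big(\cL(\xi,r;z,s)+\cL(z,s;\zeta,t)\big)\qquad(r<s<t).
\]
Its law is invariant when values, space and time are scaled with exponents $1:2:3$, and $\cL(0,0;0,1)$ is distributed as $\chi$. Geodesics, meaning paths whose length equals the value of $\cL$ between their endpoints, exist. By \cite[Corollary 10.7]{DOV}, for each $T$ there is an almost surely finite $B$ with
\begin{equation}\label{eq:parabola}
\Big|\cL(\xi,s;\zeta,t)+\frac{(\xi-\zeta)^2}{t-s}\Big|\le B\log^2(2+|\xi|+|\zeta|)\qquad(\xi,\zeta\in\mathbb R,\ -T\le s<t\le T).
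\end{equation}
We also use the standard facts that $\E\chi<0$ and $\log\P(\chi>x)=-\frac43x^{3/2}+O(\log x)$ as $x\to\infty$.

For $a\ge0$, let $\Pi^a$ consist of the points of $\bar\Pi$ with mark at most $1-a\lambda^{-2}$, and let $\cG^a$ denote the maximal score in $\Pi^a$. Dauvergne and Vir\'ag \cite[Theorem 1.7 and the remarks following it]{DV} proved that, along any sequence $\lambda\to\infty$, there is a coupling in which
\begin{equation}\label{eq:DV}
\cG^0\to\cL\quad\text{almost surely, uniformly on compact sets}.
\end{equation}

\subsection{The effect of thinning}

\begin{lemma}\label{lem:rigid}
Let $\cL,\cL'$ be coupled directed landscapes such that the pair $(\cL,\cL')$ is independent over time intervals with disjoint interiors. Suppose that for some constant $a$, almost surely, $|\cL-\cL'|(\xi,s;\zeta,t)\le a(t-s)$ at all points. Then $\cL=\cL'$ almost surely.
\end{lemma}

\begin{proof}
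We use a Lindeberg-type replacement. Fix $(\xi,s;\zeta,t)$, let $D$ be the value of $\cL-\cL'$ there, and put $A:=a(t-s)$. Divide $[s,t]$ into $k$ equal intervals. Let $S_j,S_j'$ be the two landscapes across the $j$th interval, viewed as functions of the two spatial variables. Write $(S*S')(x,y):=\sup_z(S(x,z)+S'(z,y))$ and
\[
M_j:=(S_1*\dots*S_j*S'_{j+1}*\dots*S'_k)(\xi,\zeta).
\]
Then $D=M_k-M_0$ and $|M_j-M_{j-1}|\le A/k$; in particular all the $M_j$ are integrable. Given the pairs $(S_i,S_i')$ with $i\ne j$, the variables $M_j$ and $M_{j-1}$ have the same law. Their difference therefore has conditional mean zero.

Let $D_j$ be the difference of $S_1*\dots*S_k$ and $S_1'*\dots*S_k'$ at $(\xi,\zeta)$ when the $j$th factor is omitted from both products. It is a function of the pairs with $i\ne j$, and $|D_j|\le A$. Hence
\[
\E D^2=\sum_{j=1}^k\E\big[(M_j-M_{j-1})(D-D_j)\big]\le A\int_0^1\E|D-D_{\lceil k\theta\rceil}|\,d\theta.
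\]
If $[r,r']$ is an interior interval of the partition, the first product with that factor omitted equals $\sup_z(\cL(\xi,s;z,r)+\cL(z,r';\zeta,t))$. As $[r,r']$ shrinks to a point of $(s,t)$, this tends to $\cL(\xi,s;\zeta,t)$, by continuity, \eqref{eq:parabola} and the composition law. The same holds for $\cL'$. So $D_{\lceil k\theta\rceil}\to D$ almost surely for each $\theta\in(0,1)$, and bounded convergence gives $\E D^2=0$. Continuity finishes the proof.
\end{proof}

\begin{corollary}\label{cor:thin}
For fixed $a\ge0$, as $\lambda\to\infty$, we have $(\cG^0-\cG^a)(\xi,s;\zeta,t)\to a(t-s)$ in probability, uniformly on compact sets.
\end{corollary}

\begin{proof}
The process $\Pi^a$ is homogeneous, with $\lambda$ replaced by $\lambda_a:=\lambda(1-a\lambda^{-2})^{1/6}$, and $2\lambda_a^3=2\lambda^3-a\lambda+o(1)$. By \eqref{eq:DV}, each of $\cG^0$ and $\cG^a+a(t-s)$ converges in law to a directed landscape. Let $(\cL,\cL')$ be a subsequential joint limit. It inherits independence over time intervals.

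For fixed endpoints, a geodesic of $\bar\Pi$ has $(2+o(1))\lambda^3(t-s)$ points, in probability. Each is deleted independently with probability $a\lambda^{-2}$. Thus $0\le\cG^0-\cG^a\le2a(t-s)+o(1)$ in probability. It follows that $|\cL-\cL'|\le a(t-s)$ at all rational points, and so everywhere. By Lemma~\ref{lem:rigid}, $\cL=\cL'$.
\end{proof}

\subsection{Convergence of the passage time}

\begin{proposition}\label{prop:limit}
If $\lambda\to\infty$ and $T_\lambda\to T\in(0,\infty)$, then $Z_{0,T_\lambda}\to\cZ_T$ in distribution, with convergence of all moments. The supremum in \eqref{eq:Z} is almost surely attained.
\end{proposition}

\begin{proof}
All moments are bounded by \eqref{eq:one}, so it suffices to prove convergence in distribution along a subsequence of any given sequence. By \eqref{eq:DV} and Corollary~\ref{cor:thin} we may assume that, almost surely, $\cG^a\to\cL-a(t-s)$ uniformly on compact sets for every rational $a\ge0$. Fix such an outcome. We show that $Z_{0,T_\lambda}\to\cZ_T$. When a partition of $[0,T]$ is applied to the Poisson model, its last point is understood to be $T_\lambda$.

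Let $T':=T+1$, take $B$ from \eqref{eq:parabola} for $[-T',T']$, and put $B_R:=2B\log^2(2+2R)+1$. Fix $R>0$ and $h\in(0,T']$. For all large $\lambda$,
\begin{equation}\label{eq:apriori}
\cG^0(\xi,s;\zeta,t)\le\cG^0(\xi,s-h;\zeta,t)-\cG^0(\xi,s-h;\xi,s)\le B_R-\frac{(\xi-\zeta)^2}{2h}
\end{equation}
whenever $|\xi|,|\zeta|\le R$, $0\le s\le t\le T'$ and $t-s\le h$. Indeed, the arguments of the two middle terms range over a compact set. The bound also applies to scores in any subset of $\bar\Pi$.

\smallskip
{\bf Lower bound.} Let $\gamma$ be a path in \eqref{eq:Z} of finite length; the geodesic of $\cL$ is one such path. Let $R:=\max|\gamma|+1$ and $0<\delta<1$. Take a partition $(t_i)$ of $[0,T]$ with small equal steps $h$, and set
\begin{equation}\label{eq:wi}
w_i:=\cL(\gamma(t_{i-1}),t_{i-1};\gamma(t_i),t_i).
\end{equation}
Applying \eqref{eq:parabola} to $[0,t_{i-1}]$ and $[t_i,T]$ shows that $w_i\ge\|\gamma\|_\cL-B_R$. Choose a rational $a_i$ between $(|\gamma(t_{i-1})|+\delta)^2$ and $(|\gamma(t_{i-1})|+2\delta)^2$.

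A geodesic of $\Pi^{a_i}$ between the endpoints in \eqref{eq:wi} has limiting score $w_i-a_ih$, which is bounded below independently of $i$ and $h$. If it moved a distance $\delta$ from its initial position, we could split it at the first such time and apply \eqref{eq:apriori} with $2h$, bounding its score by $2B_R-\delta^2/(4h)$. For small $h$ and large $\lambda$ this is impossible. Its points then have marks at most $1-a_i\lambda^{-2}\le1-u^2\le\sech^2u$, so they belong to $\Pi$. Concatenation gives
\[
\liminf Z_{0,T_\lambda}\ge\sum_i(w_i-a_ih)\ge\|\gamma\|_\cL-h\sum_ia_i.
\]
Letting $h\to0$, then $\delta\to0$, and optimizing over $\gamma$ gives $\liminf Z_{0,T_\lambda}\ge\cZ_T>-\infty$.

\smallskip
{\bf Upper bound.} Let $\gamma_\lambda$ be a geodesic for $Z_{0,T_\lambda}$, extended by zero to $[0,T']$. Its score is bounded below, as just shown. If it reached $|\xi|=R$, its score would be at most $2B_R-R^2/T'$ by \eqref{eq:apriori}. So the paths are eventually bounded by some $R$. If $\gamma_\lambda$ moved by $\delta$ within time $h$, its score would be at most $3B_R-\delta^2/(2h)$ for large $\lambda$. So the paths are also equicontinuous. Pass to a subsequence along which $Z_{0,T_\lambda}$ tends to its limit superior and $\gamma_\lambda$ converges uniformly to a path $\gamma$.

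Take any partition $(t_i)$ and define $w_i$ by \eqref{eq:wi}. Let $a_i$ be zero or a positive rational less than $\min_{[t_{i-1},t_i]}\gamma^2$. Since $\sech^2(\xi/\lambda)=1-\xi^2\lambda^{-2}+O(R^4\lambda^{-4})$ for $|\xi|\le R$, the points collected by $\gamma_\lambda$ during the $i$th interval eventually lie in $\Pi^{a_i}$. Optimizing over the $a_i$, we get
\[
\limsup Z_{0,T_\lambda}\le\sum_iw_i-\sum_i(t_i-t_{i-1})\min_{[t_{i-1},t_i]}\gamma^2.
\]
Refining the partition cannot increase $\sum_iw_i$, so the infimum of the right side is $\|\gamma\|_\cL-\int_0^T\gamma^2\le\cZ_T$. Together with the lower bound, this proves convergence and shows that $\gamma$ attains the supremum.
\end{proof}

\subsection{Properties of the limit}

Let $\cZ_{s,t}$ be the analogue of \eqref{eq:Z} on $[s,t]$. These variables are superadditive, stationary, and independent over intervals with disjoint interiors.

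\begin{lemma}\label{lem:law}
For every $T>0$, the law of $\cZ_T$ has support unbounded above. It is neither Gaussian nor the law of $a\chi+b$ with $a>0$.
\end{lemma}

\begin{proof}
By scaling, $h^{-1/3}\cZ_h$ is distributed as $\sup_\gamma(\|\gamma\|_\cL-h^2\int_0^1\gamma^2)$, over paths on $[0,1]$ vanishing at both ends. Testing with the geodesic shows that this tends to $\cL(0,0;0,1)$ as $h\to0$. So for large $k$,
\[
\P(\cZ_T\ge k^{2/3}T^{1/3})\ge\P\big(\cZ_{T/k}\ge(T/k)^{1/3}\big)^k\ge c^k.
\]
Thus $\cZ_T$ is unbounded above, with a heavier tail than any Gaussian.

Let $X:=\cL(0,0;0,T)\ge\cZ_T$. Ganguly, Hegde and Zhang \cite[Theorem 1.1]{GHZ} showed that, conditioned on $X>x$, the geodesic multiplied by $x^{1/4}$ converges in law, in the uniform topology, to a multiple of Brownian bridge as $x\to\infty$. Its penalty $\int\gamma^2$ therefore tends to zero in conditional probability. For each $\delta>0$ and all large $x$ this gives
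\[
\tfrac12\P(X>x+\delta)\le\P(\cZ_T>x)\le\P(X>x).
\]
If $\cZ_T$ had the law of $aX+b$, the tail asymptotics of $\chi$ would force $a=1$ and $b=0$. Then $\cZ_T=X$ almost surely, and the maximizer in \eqref{eq:Z} would be the zero path. But the zero path has length $-\infty$: a partition into $k$ equal parts gives $(T/k)^{1/3}$ times a sum of $k$ independent copies of $\chi$, and $\E\chi<0$.
\end{proof}

\section{Increasing subsequences}\label{sec:inc}

In this section we assemble the proofs of the three theorems on $L_n$.

\subsection{Bounded $n(1-q)$}

\begin{proof}[Proof of Theorem~\ref{thm:cross}]
In both cases the normalization has order $n^{1/6}$, so by Corollary~\ref{cor:compare} we may replace $L_n$ by $G_t$ with $t=\tau(\beta)$. If $\beta_*=0$ then $t\to0$ and $\ell=\sqrt N\,t/2\sim\sqrt n$, and the claim follows from \eqref{eq:BDJ}, \eqref{eq:homog} and \eqref{eq:thin}. If $\beta_*>0$, apply Proposition~\ref{prop:limit} and Lemma~\ref{lem:law}.
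\end{proof}

\subsection{The Gaussian regime}

\begin{proposition}\label{prop:clt}
The limits \eqref{eq:constants} exist and are finite and positive. If $\lambda,t\to\infty$ with $t\le\lambda$, then $\E Z_{0,t}/t\to-\kappa_0$, $\var(Z_{0,t})/t\to\sigma_0^2$, and $(Z_{0,t}-\E Z_{0,t})/\sqrt t\to\mathcal N(0,\sigma_0^2)$ in distribution.
\end{proposition}

\begin{proof}
Fix $h\ge3$ and divide $[0,t]$ into $k=\lfloor t/h\rfloor$ equal intervals. By Proposition~\ref{prop:near} and Lemma~\ref{lem:add}, $Z_{0,t}$ is a sum of $k$ independent copies of $Z_{0,t/k}$ plus an error $D$, with $|\E D|\le Kk$ and $\sd(D)\le4K\sqrt k$. By Proposition~\ref{prop:limit}, the summands converge to $\cZ_h$ with all moments. Therefore
\[
\limsup\Big|\frac{\E Z_{0,t}}t-\frac{\E\cZ_h}h\Big|\le\frac Kh,\qquad
\limsup\Big|\frac{\sd(Z_{0,t})}{\sqrt t}-\frac{\sd(\cZ_h)}{\sqrt h}\Big|\le\frac{4K}{\sqrt h}.
\]
Comparing two values of $h$ shows that the limits \eqref{eq:constants} exist and are finite. The claims about the mean and variance follow, as does the bound
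\begin{equation}\label{eq:meanZ}
|\E\cZ_h+\kappa_0h|\le K\qquad(h\ge3).
\end{equation}
By Lyapunov's theorem, the centered sum divided by $\sqrt t$ converges to $\mathcal N(0,\var(\cZ_h)/h)$. Since $\sd(D)/\sqrt t\le4K/\sqrt h$, letting $h\to\infty$ gives the central limit theorem.

It remains to prove positivity. Since $\E\cZ_h\le h^{1/3}\E\chi\to-\infty$, \eqref{eq:meanZ} forces $\kappa_0>0$. Let $\mathcal F_j$ be generated by the landscape on $[3j-3,3j]$. For $1\le j\le k$, with $\cZ_0:=0$, superadditivity and \eqref{eq:meanZ} give
\[
\E(\cZ_{3k}\mid\mathcal F_j)-\E\cZ_{3k}\ge\cZ_{3j-3,3j}+\E\cZ_{3j-3}+\E\cZ_{3k-3j}-\E\cZ_{3k}\ge\cZ_{3j-3,3j}-3K.
\]
The $\mathcal F_j$ are independent, so Bessel's inequality yields
\[
\var(\cZ_{3k})\ge\sum_{j=1}^k\var\big(\E(\cZ_{3k}\mid\mathcal F_j)\big)\ge k\,\E(\cZ_3-3K)_+^2.
\]
The last expectation is positive by Lemma~\ref{lem:law}, and so $\sigma_0>0$.
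\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
Since $\lambda\beta=2^{-1/3}n(1-q)^{5/6}$ and $\lambda^2\beta=2^{-2/3}n(1-q)^{2/3}$, we must show that $(L_n-\sqrt N\,\tau(\beta))/\lambda$ has mean $-(\kappa_0+o(1))\beta$ and variance $(\sigma_0^2+o(1))\beta$, and is asymptotically normal. By passing to subsequences it suffices to treat two cases.

\smallskip
{\bf First case: $\beta\le3\log^3N$.} Eventually $\beta\le\log^4n$ and $\tau(\beta)\le\lambda$. Also $n^{1/10}=o(\lambda)$ and $\tau(\beta)\sim\beta$. The claim follows from Corollary~\ref{cor:compare} and Proposition~\ref{prop:clt}.

\smallskip
{\bf Second case: $\beta>3\log^3N$.} Let $k:=\lfloor\beta/\log^3N\rfloor$, let $n_i:=\lfloor in/k\rfloor$, and set
\[
X_{i,j}:=\frac1\lambda\Big(L_{n_i,n_j}-\frac{n_j-n_i}{\sqrt N}-2\sqrt N\log2\Big).
\]
By \eqref{eq:tau}, this centering differs from $\sqrt N\,\tau((n_j-n_i)/N)$ by $o(1)$. Let $m:=\lceil4N\log N\rceil$, which is eventually smaller than every block length $n_i-n_{i-1}$. The first case applies to $L_m$ and $L_{2m}$, and gives
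\[
2\E L_m-\E L_{2m}=2\sqrt N\log2+O(\lambda\log N),\qquad\sd(L_m)+\sd(L_{2m})=O(\lambda\sqrt{\log N}).
\]
Applying \eqref{eq:cut} to the pattern on each union of consecutive blocks, we see that Lemma~\ref{lem:add} holds for $(X_{i,j})$ with $C\log N$ in place of $K$. Thus $X_{0,k}-\sum_iX_{i-1,i}$ has mean $O(k\log N)=o(\beta)$ and standard deviation $O(\sqrt k\log N)=o(\sqrt\beta)$.

The numbers $\beta_i:=(n_i-n_{i-1})/N$ take at most two values and fall under the first case. Hence $\E X_{i-1,i}=-(\kappa_0+o(1))\beta_i$, uniformly in $i$. Convergence in distribution together with convergence of second moments implies convergence in the $L^2$ Wasserstein metric. So $X_{i-1,i}-\E X_{i-1,i}$ can be coupled with an $\mathcal N(0,\sigma_0^2\beta_i)$ variable at $L^2$ distance $o(\sqrt{\beta_i})$. Take these couplings to be independent. The centered sum is then within $o(\sqrt\beta)$ in $L^2$ of an $\mathcal N(0,\sigma_0^2\beta)$ variable, which completes the proof.
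\end{proof}

\subsection{The whole range of $q$}

\begin{lemma}\label{lem:smallq}
Fix $q_0<1$. For $n\ge2$ and $0<q\le q_0$ we have $cnq\le\var(L_n)\le Cnq$, with constants depending on $q_0$. If in addition $nq\to\infty$, then $L_n$ is asymptotically normal.
\end{lemma}

\begin{proof}
By the first bound in Proposition~\ref{prop:cut}, Lemma~\ref{lem:add} applies to any division into blocks, with $K=C\sqrt q$. Blocks of length one give the upper bound.

Call $j\le n/2$ \emph{isolated} if $\pi$ maps each of $\{1,\dots,2j-2\}$ and $\{2j-1,2j\}$ to itself. This has probability $(q)_{2j-2}(q)_2(q)_{n-2j}/(q)_n\ge c$. Condition on the set of isolated indices and on $\pi$ outside the corresponding pairs. These pairs are then inverted independently, each with probability $q/(1+q)$, and each inversion lowers $L_n$ by exactly one. Averaging the conditional variance gives the lower bound.

If $nq\to\infty$, use $\lceil n/h\rceil$ blocks of length at most $h$, where $h\to\infty$ and $h=o(\sqrt{nq})$. The error in Lemma~\ref{lem:add} has standard deviation $o(\sqrt{nq})$. The independent summands are bounded by $h=o(\sd(L_n))$, so Lindeberg's theorem applies.
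\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Every sequence of pairs $(n,q)$ with $n\ge2$ has a subsequence of one of four kinds: $q$ is bounded away from $1$; $q\to1$ with $n$ constant; $n\to\infty$ with $\beta$ convergent; or \eqref{eq:regime} holds. Along each kind, the ratio in the theorem stays bounded away from $0$ and $\infty$. This follows, respectively, from Lemma~\ref{lem:smallq}, from convergence to the uniform measure on $S_n$, from Theorem~\ref{thm:cross} and from Theorem~\ref{thm:gauss}. The variance bounds follow.

If $nq_n(1-q_n)\to\infty$, only the first and last kinds occur, and both give a normal limit. Otherwise there is a subsequence along which either $\beta$ converges or $nq_n$ is bounded. In the former case the standardized limit is not Gaussian, by Theorem~\ref{thm:cross}. In the latter, $L_n$ is integer valued with bounded variance, so its standardization cannot have a Gaussian limit.
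\end{proof}

\section{Decreasing subsequences}\label{sec:dec}

In this section we prove Theorem~\ref{thm:lds}. Its assumptions say that $n/N\to\infty$ and $\log n=o(\sqrt N)$. Let $D_m$ be the $\LDS$ of a permutation with law $\mu_{m,q}$. By Lemma~\ref{lem:rect} it is stochastically increasing in $m$. The theorem of Mueller and Starr \cite{MS}, applied to the reversed permutation, states that for fixed $b>0$ and $m=\lceil bN\rceil$,
\begin{equation}\label{eq:MS}
D_m/\sqrt N\to\psi(b):=2\arcsin\sqrt{1-e^{-b}}\quad\text{in probability as }N\to\infty.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lds}]
The lower bound follows from \eqref{eq:MS}, since $\psi(b)\to\pi$ as $b\to\infty$.

For the upper bound, fix $b>\log2$ and $\delta>0$. Constants below may depend on both. Apply Proposition~\ref{prop:couple} with size $m=\lceil bN\rceil$ and $\alpha=\frac15$. By \eqref{eq:MS}, the $\LDS$ of the independent sample, call it $D'$, has median $M\sim\psi(b)\sqrt N$. Talagrand's inequality \cite[Section 7.1]{T} gives $\P(D'\ge M+r)\le2\exp(-r^2/(4(M+r)))$. Taking $r=\delta\sqrt N/4$ here and in Proposition~\ref{prop:couple}, we obtain for large $N$
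\begin{equation}\label{eq:ldstail}
\P\big(D_m>(\psi(b)+\delta)\sqrt N\big)\le e^{-c\sqrt N}.
\end{equation}

For $0\le j\le n$, each of the rectangles $[0,j]\times[j,n]$ and $[j,n]\times[0,j]$ contains $J_j$ points. The probability that $\pi_n(\{1,\dots,j\})=S$ is proportional to $q^{|\{(s,s'):\,s\in S,\ s'\notin S,\ s>s'\}|}$. Summing over $S$ gives the known $q$-hypergeometric law (compare \cite{SW})
\[
\P(J_j=k)\propto\frac{q^{k^2}}{(q)_k^2\,(q)_{j-k}\,(q)_{n-j-k}}\qquad(0\le k\le\min(j,n-j)).
\]
Hence $\P(J_j=k+1)\le(q^k/(1-q^k))^2\,\P(J_j=k)$ for $k\ge1$. The factor is at most $1-c$ once $k\ge\frac12(b+\log2)N$, so $\P(J_j>m)\le Ce^{-cN}$. By Lemma~\ref{lem:rect}, \eqref{eq:ldstail} and a union bound, with probability at least $1-Cne^{-c\sqrt N}=1-o(1)$, none of these rectangles contains a decreasing subsequence longer than $(\psi(b)+\delta)\sqrt N$.

A decreasing subsequence crosses the diagonal at most once. So for some $j$, all but at most two of its points lie in the two rectangles with index $j$. Thus $\LDS(\pi_n)\le2(\psi(b)+\delta)\sqrt N+2$ with probability tending to one. Let $\delta\downarrow0$ and $b\downarrow\log2$, and note that $2\psi(\log2)=\pi$.
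\end{proof}

\section{Discussion and open questions}\label{sec:open}

\begin{enumerate}
\item (The constants). We have identified $\kappa$ and $\sigma$ through \eqref{eq:constants}, but have no closed form for them or for the law of $\cZ_T$. Is the directed landscape with a quadratic potential exactly solvable?

\item (Rates). Corollary~\ref{cor:thin} is proved by compactness and gives no rate. When $\beta\to\infty$, our error term for $\E L_n$ may therefore exceed the standard deviation, which is why the central limit theorem is centered at the exact mean. How far does the expansion of $c(q)$ continue?

\item (Fluctuations of $\LDS$). We have not treated the fluctuations of $\LDS$, or equivalently those of $\LIS$ for $q>1$. For bounded $\beta$ we expect \eqref{eq:Z} to appear with the sign of the potential reversed. For $\beta\to\infty$ many locations along the diagonal compete, and an extreme value law seems plausible.
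\end{enumerate}

\end{document}
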